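\documentclass[centertags,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\def\P{\mathbf P}
\def\cC{\mathcal C}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\cX{\mathcal X}
\def\fq{\mathbf F_{q^2}}
\def\fp{\mathbf F_{p^2}}
\def\pr{{\rm pr}}
\def\PGU{{\rm PGU}}

\begin{document}
\title[Curves covered by the Hermitian curve]{Curves of large gonality covered by the Hermitian curve over $\fp$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime and $\cH_p$ the Hermitian curve of degree $p+1$. We prove that there is an absolute constant $\gamma_0$, independent of $p$, such that every separable covering from $\cH_p$ onto a curve of gonality at least $\gamma_0$ is Galois, and is unique up to an automorphism of $\cH_p$. This was known for coverings of degree at most $p/3$, whose targets have genus at least $p$. Here the degree is unrestricted and the genus may stay bounded as $p$ grows. It follows that a non-singular plane curve covered by $\cH_p$ is a cyclic cover of the line, once its degree exceeds an absolute constant. The Galois property is also proved for Fermat curves in characteristic zero.
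\end{abstract}

\maketitle

\section{Introduction}\label{s1}

A non-singular, geometrically irreducible projective curve of genus $g$ over $\fq$ is $\fq$-maximal if it has $q^2+1+2qg$ rational points. The main example is the Hermitian curve $\cH_q$,
\begin{equation}\label{hermitian}
X_0^{q+1}+X_1^{q+1}+X_2^{q+1}=0\, ,
\end{equation}
and every curve which it covers over $\fq$ is again maximal \cite[Prop. 6]{lachaud}. Which maximal curves arise in this way is a central question of the subject. Aguglia, Korchm\'aros and Torres \cite[Section 3]{akt} showed that all maximal Hurwitz curves do. Giulietti and Korchm\'aros \cite{gk} found maximal curves which do not, and a first such curve with $q$ prime was given in \cite{bmn}.

The quotients of $\cH_q$ by subgroups of its automorphism group $\PGU(3,q)$ can be studied by group theory; see \cite{gsx} and \cite{hkt}. Arbitrary coverings are much less understood. For this reason many results only say that a given curve is not \emph{Galois} covered; see for instance \cite{dm} and, for $q$ prime, \cite{bmt}. Ma and Wang \cite[Theorem B]{mw} proved that a separable covering $\cH_q\to\cX$ of degree at most $q/3$ is Galois and is unique up to $\PGU(3,q)$. By \cite[Lemma 2.3]{mw}, that hypothesis forces $\cX$ to have genus at least $q$. For curves of smaller genus the degree can have order $q^2$. Some hypothesis is needed, since there are curves which are covered but not Galois covered by $\cH_q$ \cite[Theorem C]{mw1}.

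In this paper we remove the restriction on the degree when $q=p$ is prime. Recall that the gonality of a curve is the least degree of a non-constant rational function on it over the algebraic closure. Our main result, Theorem \ref{thm4.1}, gives an absolute constant $\gamma_0$ with the following property:
\begin{quote}
{\em If $\cX$ has gonality at least $\gamma_0$, then every separable covering $\cH_p\to\cX$ is Galois, and any two such coverings differ by an automorphism of $\cH_p$.}
\end{quote}
Thus, apart from curves of bounded gonality, the curves covered by $\cH_p$ are classified by conjugacy classes of subgroups of $\PGU(3,p)$, and their automorphism groups are read off from normalizers; see Corollary \ref{cor4.1}. In Section \ref{s5} we apply this to the class of curves considered in \cite{akt}. A non-singular plane curve of large degree covered by $\cH_p$ must be a cyclic cover of the line, as the Fermat and Hurwitz curves are; see Theorem \ref{thm5.1}.

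The theorem becomes false if gonality is replaced by genus, or if $p$ is replaced by an arbitrary prime power; see Remarks \ref{rem4.1} and \ref{rem4.2}. We do not classify the coverings in those two situations. The constant $\gamma_0$ is effectively computable, but the value given by the proof is very large.

As in \cite{mw}, the aim is to show that each component $Z$ of a fibre product $\cH_p\times_\cX\cH_p$ is the graph of an automorphism. In Sections \ref{s2} and \ref{s3}, which apply to any non-singular plane curve, we extend $Z$ to a surface in $\P^2\times\P^2$ with little ramification over the plane. This uses the method of Castelnuovo and Halphen (see \cite{harris}) and an interpolation estimate of the kind found in \cite{cp}. It is analogous to the extension theorems for morphisms which go back to \cite{serrano}. In Section \ref{s4} we differentiate (\ref{hermitian}) on that surface and find that the surface is the graph of a projectivity. Section \ref{s6} does the same for Fermat curves in characteristic zero.

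We work over an algebraically closed field $k$. All constants implied by the symbol $O$ are absolute.

\section{The generic fibre of a covering}\label{s2}

Let $\cC$ be a non-singular plane curve of degree $d$, and let $\pi:\cC\to\cX$ be a separable covering of degree $D$ onto a non-singular curve of genus $g$ and gonality $\gamma\ge4$. Since $\gamma\le g+1$ and $D(2g-2)\le d(d-3)$, we have
\begin{equation}\label{eq2.1}
D\le d^2/\gamma\, ,\qquad\text{and in particular}\qquad d\ge\sqrt\gamma\, .
\end{equation}

Let $\Omega$ be an algebraic closure of $k(\cX)$. The generic fibre of $\pi$ is a set $F\subset\P^2(\Omega)$ of $D$ points. They are separable over $k(\cX)$ and conjugate to one another.

Let $W$ be a non-zero ternary form over $\Omega$. Its coefficients define a morphism from a finite cover $\cX'$ of $\cX$ to a projective space. The \emph{height} $h(W)$ is the degree of the pull-back of $\cO(1)$, divided by the degree of $\cX'\to\cX$. It is non-negative and invariant under conjugation, and it is additive on products by Gauss's lemma. If $W$ has coefficients in $k(\cX)$, then either $h(W)\ge\gamma$ or $W$ is proportional to a form over $k$.

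\begin{lemma}\label{lemma2.1}
A non-zero form $W$ of degree $w$ over $\Omega$ vanishes at no more than
$$
\frac{2}{\sqrt\gamma}\,\bigl(wd+D\,h(W)\bigr)
$$
points of $F$.
\end{lemma}

\begin{proof}
The bound is additive, so we may assume that $W$ is irreducible. Suppose that the number $s$ of its zeros in $F$ exceeds the bound. By (\ref{eq2.1}), $s^2>4Dw^2$. As $s\le D$, this gives $s>4w^2$. By B\'ezout's theorem, $W$ is then, up to a scalar, the only form of degree $w$ vanishing at these $s$ points. So if one coefficient is normalized to be $1$, all are separable over $k(\cX)$.

Let $W_1,\dots,W_r$ be the conjugates of $W$. Each vanishes at $s$ points of $F$, and two of them have at most $w^2$ common zeros. Put $t=\lceil s/w^2\rceil$. If $r\ge t$, then
$$
D\ge ts-\binom t2w^2\ge \frac{ts}{2}\ge\frac{s^2}{2w^2}>2D\, ,
$$
which is absurd. Hence $(r-1)w^2<s$, and some point of $F$ is a zero of exactly one $W_i$. By conjugacy this holds for every point of $F$, so $D=rs$.

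The product $W_1\cdots W_r$ has coefficients in $k(\cX)$ and height $Dh(W)/s<\sqrt\gamma/2$. So it is proportional to a form over $k$, and therefore so is $W$. Since $W$ vanishes at a generic point of $\cC$, it is the equation of $\cC$. Then $s>4d^2>D$, a contradiction.
\end{proof}

Now let $\pi_1,\pi_2:\cC\to\cX$ be separable coverings, possibly equal, whose degrees satisfy
\begin{equation}\label{eq2.2}
1/2\le D_1/D_2\le2\, .
\end{equation}
Let $Z$ be an irreducible component of the curve $\{(P,Q):\pi_1(P)=\pi_2(Q)\}\subset\cC\times\cC$. Its two projections to $\cC$ are separable. We denote their degrees by $\delta_1,\delta_2$ and put $\delta=\max(\delta_1,\delta_2)$. Then $\delta_1D_1=\delta_2D_2$, so $\delta_i\ge\delta/2$. Also $\delta\le\max(D_1,D_2)\le d^2/\gamma$.

\begin{corollary}\label{cor2.1}
\begin{enumerate}
\item[\rm(1)] If a non-zero section of a line bundle $\cL\boxtimes\cO(w)$ on $\cC\times\P^2$ vanishes on $Z$, then $wd+\deg\cL\ge\sqrt\gamma\,\delta/8$. The same holds with the factors interchanged.
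\item[\rm(2)] If a non-zero form of bidegree $(a_1,a_2)$ on $\P^2\times\P^2$ vanishes on $Z$, then $a_1+a_2\ge\sqrt\gamma\,\delta/(8d)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Evaluate the section at a point $P$ of the generic fibre of $\pi_1$. This gives a non-zero form of degree $w$ and height at most $\deg\cL/D_1$. It vanishes at the $\delta_1$ points $Q$ with $(P,Q)\in Z$, which lie in the generic fibre of $\pi_2$. By Lemma \ref{lemma2.1} and (\ref{eq2.2}), $\delta/2\le 2(wd+2\deg\cL)/\sqrt\gamma$.

(2) If the form is non-zero on $\cC\times\P^2$, apply (1). Otherwise $a_1\ge d\ge\gamma\delta/d$.
\end{proof}

\section{The extension of a correspondence to the plane}\label{s3}

We keep the notation above and embed $\P^2\times\P^2$ in $\P^8$ by the Segre map. We first need some genus bounds which are valid in every characteristic. The Hilbert function of a reduced subscheme $Y\subset\P^8$ is denoted by $h_Y$, and the arithmetic genus of a curve by $p_a$.

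\begin{lemma}\label{lemma3.1}
Let $B\subset\P^8$ be the zero set of some forms of degree at most $a$.
\begin{enumerate}
\item[\rm(1)] If $\Gamma$ is a set of isolated points of $B$, then $h_\Gamma(t)=\#\Gamma$ for $t\ge8a$.
\item[\rm(2)] If a curve $Y$ of degree $e$ is an irreducible component of $B$, then $h_Y(t)>(t-8a)e$ for all $t\ge0$, and $p_a(Y)\le8ae$.
\item[\rm(3)] Let $E\subset B$ be an integral curve of degree $n$. Suppose that all components of $B$ containing $E$ are surfaces, and let $e$ be the least of their degrees. Then
$$
p_a(E)\le \frac{n^2}{2e}+720\,an\, .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is the classical argument with the Bezoutian. Choose an affine chart containing $\Gamma$. Taking general linear combinations of the equations, we find polynomials $G_1,\dots,G_8$ of degree at most $a$ which have the points of $\Gamma$ as isolated common zeros. Write
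$$
G_i(x)-G_i(y)=\sum_jg_{ij}(x,y)(x_j-y_j)\, ,\qquad \Delta=\det(g_{ij})\, ,
$$
with $\deg g_{ij}<a$. Fix $P\in\Gamma$, and let $R$ be the localization of $k[y]/(G_1,\dots,G_8)$ at $P$. For $Q\in\Gamma$, Cramer's rule gives $(Q_j-y_j)\Delta(Q,y)=0$ in $R$ for all $j$. So $\Delta(Q,y)=0$ in $R$ if $Q\ne P$. On the other hand, $\Delta(P,y)$ is the determinant of a matrix expressing the regular sequence $(G_i)$ in terms of the regular sequence $(y_j-P_j)$. It is therefore non-zero in $R$ \cite[Cor. 2.3.10]{bh}. For a suitable linear map $\lambda:R\to k$, the polynomial $x\mapsto\lambda(\Delta(x,y))$ thus vanishes on $\Gamma\setminus\{P\}$ but not at $P$. Its degree is less than $8a$.

(2) A general hyperplane $\Pi$ meets $Y$ in $e$ distinct points, which are isolated in $B\cap\Pi$. Hence $h_Y(t)-h_Y(t-1)\ge h_{Y\cap\Pi}(t)=e$ for $t\ge8a$. This gives the first assertion. The second follows by comparison with the Hilbert polynomial $te+1-p_a(Y)$.

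(3) Let $\Pi$ be a general hyperplane, and put $\Gamma=E\cap\Pi$, $T=n/e$ and $b=\lceil T\rceil+8a$. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{jou}, the components of $B\cap\Pi$ which meet $\Gamma$ are integral curves containing $\Gamma$. They have degree at least $e$, and one of them, say $Y$, has degree $e$. By (2), each has Hilbert function greater than $n$ in degree $b$. So a general form of degree $b$ vanishing on $\Gamma$ vanishes on none of them. By (1), $h_\Gamma(t)=n$ for $t\ge8b$. Summing the inequalities $h_E(t)-h_E(t-1)\ge h_\Gamma(t)$, we obtain
$$
p_a(E)\le\sum_{1\le t<8b}\bigl(n-h_\Gamma(t)\bigr)\, .
$$
If $T\le a$, the sum is at most $72an$. Let $T>a$, so that $b\le10T$. For $t<T$, a form of degree $t$ vanishing on $\Gamma$ vanishes on $Y$. So (2) gives $n-h_\Gamma(t)\le(T-t)e+8ae$. Since $h_\Gamma$ is non-decreasing, it follows that $n-h_\Gamma(t)\le9ae$ for $t\ge T$. The sum is therefore at most $T^2e/2+9ae\cdot80T$, as asserted.
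\end{proof}

\begin{proposition}\label{prop3.1}
Let $a$ be an integer with
\begin{equation}\label{eq3.1}
2\le a\le d/60000\qquad\text{and}\qquad\sqrt\gamma>200\,d^2/a^2\, .
\end{equation}
Let $B\subset\P^2\times\P^2$ be the common zero set of all forms of bidegree $(a,a)$ which vanish on $Z$. Then $Z$ lies on a two-dimensional irreducible component $S$ of $B$ with the following properties. Let $\Sigma\to S$ be a desingularization, $\pr_i:\Sigma\to\P^2$ the projections, $H_i$ the pull-back of a line by $\pr_i$, and $H=H_1+H_2$.
\begin{enumerate}
\item[\rm(1)] $H^2<5\delta$ and $H_i^2\ge\delta_i\ge9\delta/10$. Both projections are dominant and separable.
\item[\rm(2)] There are a curve $Z'$ and effective divisors $M_1,M_2$ on $\Sigma$ such that $\pr_i^*\cC=Z'+M_i$ and $M_i\cdot H=O(a\delta)$.
\item[\rm(3)] The ramification divisor $R$ of $\pr_1$ satisfies $R\cdot H=O(a\delta)$.
\end{enumerate}
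\end{proposition}

\begin{proof}
Put $\sigma=\delta_1+\delta_2$. The curve $Z$ has degree $\sigma d\le2\delta d$ in $\P^8$, so
\begin{equation}\label{eq3.2}
h_Z(a)\le 2a\delta d+1\le3a\delta d\, .
\end{equation}
The set $B$ is defined in $\P^8$ by forms of degree at most $a$.

\begin{claim}
Every component of $B$ containing $Z$ is a surface.
\end{claim}

The space of forms of bidegree $(a,a)$ has dimension greater than $a^4/4$. This exceeds $3a\delta d$, by (\ref{eq3.1}) and $\delta\le d^2/\gamma$. So $B\ne\P^2\times\P^2$.

Suppose that a component through $Z$ is a hypersurface, of bidegree $(a_1,a_2)$ with, say, $a_1\ge a_2$. Its equation divides every form of bidegree $(a,a)$ vanishing on $Z$. By Corollary \ref{cor2.1}(2),
$$
h_Z(a)\ge\left[\binom{a+2}2-\binom{a-a_1+2}2\right]\binom{a+2}2\ge\frac{(a_1+a_2)a^3}8\ge\frac{\sqrt\gamma\,\delta a^3}{64d}\, .
$$
This contradicts (\ref{eq3.1}) and (\ref{eq3.2}).

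Finally, the Riemann--Hurwitz formula for the normalization of $Z$ over $\cC$ gives
\begin{equation}\label{eq3.3}
p_a(Z)>\delta d(d-3)/2\, .
\end{equation}
This exceeds $16a\delta d$. By Lemma \ref{lemma3.1}(2), $Z$ is not itself a component, and the claim follows.

Let $S$ be a component through $Z$ of least degree $e$, and put $\theta=3000a/d\le1/20$. Lemma \ref{lemma3.1}(3) and (\ref{eq3.3}) yield
\begin{equation}\label{eq3.4}
(1-\theta)\delta\le\sigma^2/e\, ,\qquad\text{hence}\qquad H^2=e\le\frac{4\delta}{1-\theta}<4.3\,\delta\, .
\end{equation}

\begin{claim}
$S$ lies neither in $\cC\times\P^2$ nor in $\P^2\times\cC$.
\end{claim}

If $S\subset\cC\times\P^2$, then $S$ is the divisor of a section of some $\cL\boxtimes\cO(w)$. Its degree is $e=2wd+\deg\cL$. By Corollary \ref{cor2.1}(1), $e\ge\sqrt\gamma\,\delta/8$, which contradicts (\ref{eq3.4}). The other case is symmetric.

Choose an integral curve $Z'\subset\Sigma$ mapping onto $Z$. By the second claim, $\pr_i^*\cC=Z'+M_i$ with $M_i$ effective. Since $H_j$ is nef, $dH_i\cdot H_j\ge Z'\cdot H_j\ge\delta_jd$. Thus $H_i^2\ge\delta_i$ and $H_1\cdot H_2\ge\delta$. In particular, the projections are dominant and $e\ge2\sigma$. Now (\ref{eq3.4}) gives $\sigma\ge2(1-\theta)\delta$, so $\delta_i\ge9\delta/10$. It also gives
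$$
(M_1+M_2)\cdot H\le d(e-2\sigma)\le4\delta d\Bigl(\frac1{1-\theta}-(1-\theta)\Bigr)=O(a\delta)\, ,
$$
which proves (2).

Next, $\deg\pr_i=H_i^2<(4.3-2-0.9)\delta<2\delta_i$. The multiplicity of $Z'$ in $\pr_i^*\cC$, multiplied by the degree of $Z'$ over $\cC$, is at most $\deg\pr_i$. The degree of $Z'$ over $\cC$ is a multiple of $\delta_i$. So the multiplicity is $1$ and $k(Z')=k(Z)$, which is separable over $k(\cC)$. Hence $\pr_i$ is unramified at the generic point of $Z'$, and so it is separable. This completes (1).

The pull-back to $\Sigma$ of a general hyperplane is an integral curve, finite and birational over a hyperplane section $Y$ of $S$. Its arithmetic genus is at most $p_a(Y)\le8ae$. By adjunction, $K_\Sigma\cdot H\le16ae$. Since $R\sim K_\Sigma+3H_1$, part (3) follows.
\end{proof}

Let $(x_0:x_1:x_2)$ and $(y_0:y_1:y_2)$ be the coordinates on the two planes. We put $x_0=y_0=1$ and regard the other coordinates as elements of $K=k(\Sigma)$. By Proposition \ref{prop3.1}(1), $x_1,x_2$ form a separating transcendence basis. So the derivations $\partial_l=\partial/\partial x_l$ are defined on $K$. Let $\Phi$ be an equation of $\cC$, and put
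\begin{equation}\label{eq3.5}
\mu=\Phi(y)/\Phi(x)\in K^*\, .
\end{equation}
For $s\in K$ with polar divisor $(s)_\infty$, we define the \emph{size} of $s$ by $|s|=(s)_\infty\cdot H/\delta$. Since $H$ is nef, $|s+t|$ and $|st|$ are at most $|s|+|t|$. Moreover $|1/s|=|s|$ for $s\neq0$, and $|x_i|,|y_i|<5$.

\begin{lemma}\label{lemma3.2}
For $l=1,2$ and $s\in K$, we have $|\partial_ls|\le2|s|+O(a)$ and $|\partial_l\mu/\mu|=O(a)$.
\end{lemma}

\begin{proof}
The vector field $\partial_l$ is regular on $\P^2$, so its poles on $\Sigma$ are bounded by $R$. Hence $(\partial_ls)_\infty\le2(s)_\infty+R$. The poles of $\partial_l\mu/\mu$ are bounded by $R$ plus the reduced support of ${\rm div}(\mu)$. The curve $Z'$ cancels in (\ref{eq3.5}). So this support lies in the union of $M_1$, $M_2$ and the pull-backs of the two lines at infinity. Now apply Proposition \ref{prop3.1}.
\end{proof}

The next lemma says that high powers of the coordinates satisfy no linear relation with coefficients of small size.

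\begin{lemma}\label{lemma3.3}
Let $N\ge1$, and let $c_0,c_1,c_2\in K$, not all zero, satisfy $\sum c_iy_i^N=0$. Then $\sum|c_i|\ge N/3$. The same holds with $x$ in place of $y$.
\end{lemma}

\begin{proof}
The morphism $\psi=(y_0^N:y_1^N:y_2^N):\Sigma\to\P^2$ has degree $N^2H_2^2$, and $\psi^*\cO(1)=\cO(NH_2)$. Let $\mathcal V$ be the kernel of the evaluation map $\cO^3\to\cO(1)$ on $\P^2$, and let $E=\sum(c_i)_\infty$. The relation gives a non-zero map $\cO(-E)\to\psi^*\mathcal V$.

Let $Q\cong\P^1$ be a general conic. Then $\mathcal V|_Q\cong\cO_{\P^1}(-1)^2$, as the syzygies of $(s^2,st,t^2)$ are generated by two linear ones. Each component $Q'$ of $\psi^*Q$ dominates $Q$, and our map is not identically zero on it. Hence $E\cdot Q'\ge\deg(Q'\to Q)$. Summing with multiplicities gives $E\cdot2NH_2\ge N^2H_2^2$. Therefore $E\cdot H\ge NH_2^2/2\ge N\delta/3$.
\end{proof}

\section{Curves covered by the Hermitian curve}\label{s4}

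In this section $k$ has characteristic $p$, $\cC=\cH_p$ and $d=p+1$.

\begin{theorem}\label{thm4.1}
There is an absolute constant $\gamma_0$ such that the following holds for every prime $p$ and every curve $\cX$ of gonality $\gamma\ge\gamma_0$.
\begin{enumerate}
\item[\rm(1)] Every separable covering $\cH_p\to\cX$ is Galois.
\item[\rm(2)] If $\pi_1,\pi_2:\cH_p\to\cX$ are separable coverings, then $\pi_1=\pi_2\circ\alpha$ for some automorphism $\alpha$ of $\cH_p$.
\end{enumerate}
\end{theorem}

The proof needs a proposition and a lemma. In both, $\gamma$ is assumed to exceed a suitable absolute constant. By (\ref{eq2.1}), $p$ is then large as well.

\begin{proposition}\label{prop4.1}
If $\pi_1,\pi_2$ satisfy (\ref{eq2.2}), then every component $Z$ of their fibre product is the graph of an automorphism of $\cH_p$.
\end{proposition}

\begin{proof}
Let $0<\epsilon\le1/60000$ be an absolute constant, to be fixed below, and put $a=\lfloor\epsilon d\rfloor$. If $\sqrt\gamma>800/\epsilon^2$, then (\ref{eq2.1}) shows that (\ref{eq3.1}) holds. So the results of Section \ref{s3} apply, with implied constants independent of $\epsilon$.

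Put $Y_i=y_i/\mu$. Equation (\ref{eq3.5}) becomes
$$
\sum_{i=0}^2y_i^p\,Y_i=\sum_{i=0}^2x_i^p\,x_i\, .
$$
Apply $\partial_j\partial_l$, with $j,l\in\{1,2\}$. Derivations kill $p$-th powers, so
$$
\sum_{i=0}^2c_iy_i^p=0\, ,\qquad\text{where}\quad c_i=\mu\,\partial_j\partial_lY_i\, .
$$
With $\lambda_l=\partial_l\mu/\mu$, we have $c_i=(\partial_j-\lambda_j)(\partial_l-\lambda_l)y_i$. By Lemma \ref{lemma3.2}, $\sum|c_i|=O(a)=O(\epsilon p)$. Fix $\epsilon$ so that this is less than $p/3$. Lemma \ref{lemma3.3} then shows that
$$
\partial_j\partial_lY_i=0\qquad\text{for all } i,j,l\, .
$$
The common kernel of $\partial_1$ and $\partial_2$ is $K^p$. It contains $\partial_1Y_i$, $\partial_2Y_i$ and $Y_i-x_1\partial_1Y_i-x_2\partial_2Y_i$. Hence $Y=Ax$ for a $3\times3$ matrix $A$ with entries in $K^p$.

Let $\xi$ be a general point of $\Sigma$, with maximal ideal $\mathfrak m$. The functions $x_l-x_l(\xi)$ are local parameters, $Y(\xi)\ne0$, and the image of $\xi$ lies on no component of $B$ other than $S$. The entries of $A$ are $p$-th powers of functions regular at $\xi$. So $A\equiv A(\xi)\pmod{\mathfrak m^p}$.

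Let $G$ be any form of bidegree $(a,a)$ vanishing on $Z$. It vanishes on $S$, so $G(x,Ax)=0$. Therefore
$$
G(x,A(\xi)x)\in\mathfrak m^p\, .
$$
The left side is a polynomial in $x_1,x_2$ over $k$ of degree at most $2a<p$. So it is zero. This means that the graph of the rational map $x\mapsto A(\xi)x$ lies in $B$. That graph is an irreducible surface through the image of $\xi$, hence it equals $S$. Thus $H_1^2=1$, and Proposition \ref{prop3.1}(1) gives $\delta_1=\delta_2=1$.
\end{proof}

To dispense with (\ref{eq2.2}) we look at the Galois group. Let $G\subset{\rm PGL}(3,k)$ be finite of order prime to $p$, where $p>3$. Such a group lifts to characteristic zero. By the classical list \cite[Chapter V]{blichfeldt}, one of the following holds:
\begin{enumerate}
\item[\rm(a)] $G$ permutes the vertices of a triangle;
\item[\rm(b)] $G$ fixes a point and a line not through it, and acts on the line as $A_4$, $S_4$ or $A_5$;
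\item[\rm(c)] $G$ is primitive, of order $36$, $60$, $72$, $168$, $216$ or $360$.
\end{enumerate}
A non-identity element of $G$ is a \emph{homology} if it fixes a line pointwise. Otherwise it has exactly three fixed points in the plane.

\begin{lemma}\label{lemma4.1}
Let $\cX=\cH_p/G$ have genus $g$ and large gonality $\gamma$. Then $p\nmid\#G$, and
$$
d^2/2\le(2g-2)\,\#G\le d^2\, .
$$
\end{lemma}

\begin{proof}
Put $u=8d/\sqrt\gamma$. Suppose that a subgroup $U$ of $G$ leaves invariant a non-constant ratio $Q_1/Q_2$ of quadratic forms. For $P$ in the generic fibre, the form $Q_2(P)Q_1-Q_1(P)Q_2$ vanishes on the $U$-orbit of $P$, and its height is at most $2d/\#G$. By Lemma \ref{lemma2.1}, $\#U\le u$.

An element of order $p$ is unipotent. In suitable coordinates it either fixes $X_0$ and $X_1$, or is given by $(X_0,X_1,X_2)\mapsto(X_0,X_1+X_0,X_2+X_1)$. It thus leaves invariant $X_1^2/X_0^2$ or $(X_1^2-X_0X_1-2X_0X_2)/X_0^2$. Since $u<p$, the group $G$ has no such element.

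Next we count the homologies in $G$. In case (a), take the coordinate triangle. The diagonal homologies lie in three groups, each of which leaves invariant some $X_i^2/X_j^2$. A homology which interchanges two vertices is, up to renumbering, of the form $(X_0,tX_2,t^{-1}X_1)$. All those of this form leave invariant $X_1X_2/X_0^2$. An element which permutes the vertices cyclically is not a homology. So there are at most $6u$ homologies. In case (b), the kernel of the action on the line has order at most $u$, and each of its other cosets contains at most two homologies. In all three cases, therefore, there are at most $6u+360$ homologies.

The covering is tame, and a homology fixes at most $d+1$ points of $\cH_p$. By (\ref{eq2.1}), the different has degree at most
$$
3\,\#G+(d+1)(6u+360)=O(d^2/\sqrt\gamma)\, .
$$
The lemma follows from the Riemann--Hurwitz formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4.1}]
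Apply Proposition \ref{prop4.1} with $\pi_1=\pi_2=\pi$. The fibre product is then a union of $\deg\pi$ graphs of automorphisms over $\cX$, which proves (1). By (1) and Lemma \ref{lemma4.1}, any two separable coverings of $\cX$ by $\cH_p$ satisfy (\ref{eq2.2}). So Proposition \ref{prop4.1} also proves (2).
\end{proof}

\begin{corollary}\label{cor4.1}
Let $\cX$ be a curve of gonality at least $\gamma_0$ which is covered by $\cH_p$. Then $\cX\cong\cH_p/G$ for a subgroup $G$ of $\PGU(3,p)$, unique up to conjugacy, and
$$
{\rm Aut}(\cX)\cong N_{\PGU(3,p)}(G)/G\, .
$$
If $\cX$ and the covering are defined over $\fp$, the isomorphism $\cX\cong\cH_p/G$ can be taken over $\fp$.
\end{corollary}

\begin{proof}
As $\cH_p$ is defined over the prime field, any covering is a power of its Frobenius endomorphism followed by a separable covering $\pi$. Now apply Theorem \ref{thm4.1}. For the automorphism group, apply part (2) to $\beta\circ\pi$ and $\pi$, where $\beta\in{\rm Aut}(\cX)$. The last assertion holds because all automorphisms of $\cH_p$ are defined over $\fp$.
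\end{proof}

\begin{remark}\label{rem4.1}
Large genus is not enough in Theorem \ref{thm4.1}. Let $p\ge7$ and write $\cH_p$ as $y^p+y=x^{p+1}$. The functions $s=x^p+x$ and $t=x^2+2y$ define a covering of degree $p$ onto the hyperelliptic curve $s^2=t^p+t$. It is totally ramified at infinity and unramified elsewhere. The automorphism group of that curve acts on its $p+1$ Weierstrass points as ${\rm PGL}(2,p)$. So some automorphism $\tau$ of order $3$ moves the point at infinity. Composing with the quotient by $\tau$ gives a covering with unequal ramification indices in one fibre. It is not Galois, although its target has genus at least $(p-5)/6$.
\end{remark}

\begin{remark}\label{rem4.2}
Theorem \ref{thm4.1} does not hold for all prime powers. Let $q=n^3$ with $n\ge3$. Raising the coordinates to the power $n^2-n+1$ gives a covering $\cH_q\to\cH_n$. It is branched exactly over the $3(n+1)$ points on the coordinate triangle. The involutions of $\PGU(3,n)$ generate a group which is transitive on the $n^3+1$ points of $\cH_n(\mathbf F_{n^2})$. So some involution $\tau$ does not preserve the branch locus. Then $\cH_q\to\cH_n/\langle\tau\rangle$ is not Galois, although its target has gonality at least $n/2$.
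\end{remark}

\section{On plane curves covered by the Hermitian curve}\label{s5}

The Fermat curves of degree dividing $p+1$ are covered by $\cH_p$. So are the Hurwitz curves $X_0^nX_1+X_1^nX_2+X_2^nX_0=0$ with $n^2-n+1$ dividing $p+1$; see \cite[Section 3]{akt}. All of them are cyclic covers of the line. We show that this is no accident.

\begin{theorem}\label{thm5.1}
There is an absolute constant $m_0$ with the following property. Let $\cX$ be a non-singular plane curve of degree $m\ge m_0$ which is covered by $\cH_p$. Then $\cX\cong\cH_p/G$, where $G$ has order prime to $p$ and fixes a point of $\P^2$. Moreover, $\cX$ is a cyclic Galois cover of $\P^1$. In particular, it has an automorphism of order at least $m-1$.
\end{theorem}

\begin{proof}
The gonality of $\cX$ is $m-1$ \cite{hartshorne}. By Corollary \ref{cor4.1} and Lemma \ref{lemma4.1}, $\cX=\cH_p/G$ with $D=\#G$ prime to $p$. The lines of the plane of $\cX$ pull back to a base-point-free net of degree $mD$ on $\cH_p$, and $mD\le d^2/(m-3)$ by the Riemann--Hurwitz formula.

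Let $\ell$ be the least degree of a plane curve containing a divisor of this net. Then $\ell\le\sqrt{2mD}\le d/4$. The curves of degree $\ell$ cut out a complete series on $\cH_p$. So the net is cut out by three forms $\varphi_0,\varphi_1,\varphi_2$ of degree $\ell$, up to a fixed divisor of degree $\ell d-mD$. By the minimality of $\ell$, these forms have no common factor. Their ratios are $G$-invariant on $\cH_p$, hence also on $\P^2$ because $2\ell<d$. So every matrix representing an element of $G$ multiplies the three forms by a common scalar.

The rational map $\varphi=(\varphi_0:\varphi_1:\varphi_2)$ is dominant, since the closure of its image contains the non-rational curve $\cX$. Its degree is a multiple of $D$. B\'ezout's theorem for two general members of the net gives $\ell^2\ge(\ell d-mD)+\deg\varphi$. Hence $\ell(d-\ell)\le mD$, so $\ell=O(d/m)$, and
\begin{equation}\label{eq5.1}
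D\le\deg\varphi\le\ell^2\le\frac{m^2D^2}{(d-\ell)^2}\le D\bigl(1+O(1/m)\bigr)\, .
\end{equation}

Suppose that $G$ is of type (c). For large $m$, (\ref{eq5.1}) forces $D=\deg\varphi=\ell^2$, so $D=36$ and $\ell=6$. Then $\varphi$ is a morphism, and it is the quotient map by $G$. Its ramification divisor has degree $3(\ell-1)=15$, which must be the number of homologies in $G$. But the non-trivial conjugacy classes of $G\cong C_3^2\rtimes C_4$ have sizes $4,4,9,9,9$, and no union of them has $15$ elements.

Suppose next that $G$ permutes the vertices of the coordinate triangle transitively. Its diagonal subgroup $A$ has index at most $6$. Let $M$ be the set of exponent vectors of the monomials occurring in the $\varphi_i$. An element of $G$ inducing a $3$-cycle acts on $M$ as a rotation of order $3$. Each of its orbits supports at most one eigenvector with a given eigenvalue, up to a scalar. Since the $\varphi_i$ are linearly independent, $M$ has at least three orbits.

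The set $M$ lies in a translate of the lattice of $A$-invariant Laurent monomials of degree $0$. This lattice has index $\#A$ in the lattice of all Laurent monomials of degree $0$. It is invariant under the rotation, so it is hexagonal. Scale it to have minimal distance $1$. The exponent vectors of degree $\ell$ then lie in an equilateral triangle of side $\ell/\sqrt{\#A}$. For large $m$ this side is less than $\sqrt{6.1}$, by (\ref{eq5.1}), so the circumradius is less than $1.43$. There are two possibilities for the centre of the rotation.
\begin{itemize}
\item It is the centre of a smallest triangle of the translated lattice. Then only two orbits lie within distance $1.43$, at distances $1/\sqrt3$ and $2/\sqrt3$.
\item It is a point of the translated lattice. Then only that point and its six neighbours lie within distance $1.43$, so all seven belong to $M$. But an equilateral triangle containing a regular hexagon of side $1$ has side at least $3$.
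\end{itemize}
Both cases are impossible. Hence $G$ fixes a point.

It remains to find a cyclic group $U\subset\PGU(3,p)$ which centralizes $G$ and for which $\cH_p/U$ is rational. Then $U$ acts on $\cX$ with rational quotient, and its image has order at least the gonality $m-1$.

If $G$ is not diagonalizable, it is non-abelian and its fixed point is unique, hence $\fp$-rational. This point is not on $\cH_p$, because tame stabilizers are cyclic. We take for $U$ the group of order $p+1$ formed by the unitary homologies with that centre. If $G$ is diagonalizable, it lies in a maximal torus of $\PGU(3,p)$. The tori of orders $(p+1)^2$ and $p^2-1$ contain such a group of homologies. The torus of order $p^2-p+1$ is cyclic and fixes three points of $\cH_p$, so its quotient is rational by the Riemann--Hurwitz formula.
\end{proof}

\section{On curves covered by Fermat curves}\label{s6}

In characteristic zero, only finitely many curves of each genus $g\ge2$ are covered by Fermat curves \cite[Section 9]{bggp}. The results of Section \ref{s3} identify those of large gonality.

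\begin{theorem}\label{thm6.1}
There is an absolute constant $\gamma_1$ such that, in characteristic zero, every covering from a Fermat curve $X_0^d+X_1^d+X_2^d=0$ onto a curve of gonality at least $\gamma_1$ is Galois.
\end{theorem}

\begin{proof}
Take $\pi_1=\pi_2$, a component $Z$, and $a=\lfloor\epsilon d\rfloor$ as in the proof of Proposition \ref{prop4.1}. Put $u_j=x_j^d$ and $v_i=y_i^d/\mu$, so that $\sum v_i=\sum u_j$. By Lemma \ref{lemma3.2}, the logarithmic derivatives of the $u_j$ and the $v_i$ have size $O(a)$. All linear relations below among $u_0,u_1,u_2$ have coefficients of size $O(a)$. For $\epsilon$ small enough, Lemma \ref{lemma3.3} shows that they are trivial.

The equation $\sum v_i=\sum u_j$ and its two derivatives form a linear system for $v_0,v_1,v_2$. Its determinant is $d^2\det(\partial_ly_i/y_i)_{l,i=1,2}\ne0$. Hence $v_i=\sum_jb_{ij}u_j$ with $|b_{ij}|=O(a)$. Differentiating this equation gives
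$$
\sum_j\Bigl(\partial_lb_{ij}+b_{ij}\frac{\partial_lu_j}{u_j}-b_{ij}\frac{\partial_lv_i}{v_i}\Bigr)u_j=0\, .
$$
So each bracket vanishes, which means that $b_{ij}u_j/v_i$ is constant. Two non-zero entries in one row of $(b_{ij})$ would thus give a non-trivial relation between two of the $u_j$. Therefore $v_i=b_iu_{\rho(i)}$ for some map $\rho$ and some $b_i$ of size $O(a)$.

The relation $\sum b_iu_{\rho(i)}-\sum u_j=0$ is trivial too. So $\rho$ is a permutation and all $b_i=1$. Hence $y_i=\zeta_ix_{\rho(i)}/x_{\rho(0)}$ with $\zeta_i^d=1$, and $S$ is the graph of a projectivity. Thus every component $Z$ is the graph of an automorphism, and the covering is Galois.
\end{proof}

\end{document}
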